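\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\def\rr{\mathbb{R}}
\def\rn{\mathbb{R}^n}
\def\crit{2^\star}
\def\eps{\varepsilon}
\def\G{\mathcal{G}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\fa{\mathfrak{a}}
\def\one{{\bf 1}}

\title[High order critical equations without maximum principle]{Existence and unbounded energy for high order critical equations without maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J35, Secondary 35B33, 35B44, 58E05, 58J05}

\begin{document}
\begin{abstract}
We study the critical equation $Pu=\Delta_g^ku+\hbox{lot}=|u|^{\crit-2}u$ on an arbitrary closed manifold of dimension $n\geq 2k+3$. Let $a_P$ be the averaged symbol of order $2k-2$ of the difference between $P$ and the GJMS operator. If $P$ is invertible and $a_P$ is positive somewhere and has no critical zero, we obtain solutions of arbitrarily large energy. It follows that every coercive operator with $\min a_P\neq0$ has a nontrivial solution. No symmetry and no sign of the Green's function are assumed. The main tool is a pointwise control by sums of bubbles that is uniform in the number of bubbles.
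\end{abstract}
\maketitle

\section{Introduction and statement of the results}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and fix an integer $1\leq k<n/2$. We are interested in the solutions $u\in C^{2k}(M)$ to
\begin{equation}\label{eq:main}
Pu=|u|^{\crit-2}u\hbox{ in }M,\qquad \crit:=\frac{2n}{n-2k},
\end{equation}
for operators of the form
\begin{equation}\label{def:P}
P:=\Delta_g^k+\sum_{l=0}^{k-1}(\nabla^l)^*\big(A^{(l)}\nabla^l\big).
\end{equation}
Here $\Delta_g:=-\hbox{div}_g\nabla$, and $A^{(l)}$ is a smooth field of symmetric bilinear forms on $l$-tensors. The Euclidean model $\Delta^kU=|U|^{\crit-2}U$ has the positive solution
$$U(z):=a_{n,k}(1+|z|^2)^{-\frac{n-2k}{2}},\qquad a_{n,k}:=\Big(\prod_{j=-k}^{k-1}(n+2j)\Big)^{\frac{n-2k}{4k}},$$
as well as infinitely many sign-changing ones (Bartsch--Schneider--Weth \cite{BSW}).

\smallskip\noindent For coercive $P$, Robert \cite{R2} proved that solutions to \eqref{eq:main} that are bounded in $L^{\crit}(M)$ are controlled pointwise by their weak limit and finitely many rescaled copies of $U$. His theorem needs no maximum principle. In this generality, it raises two questions. Does \eqref{eq:main} have a nontrivial solution at all? And can the bound in $L^{\crit}(M)$ fail for a given operator? Our answers involve the function
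$$a_P(x):=\frac{1}{|\mathbb{S}^{n-1}|}\int_{|e|_g=1}A^{(k-1)}_x\big(e^{\otimes(k-1)},e^{\otimes(k-1)}\big)\,d\sigma(e)-c_{n,k}\,\hbox{Scal}_g(x),$$
where $c_{n,k}:=\sum_{j=1}^k\frac{(n+2j-2)(n-2j)}{4n(n-1)}$. It vanishes when $P$ is the conformally covariant GJMS operator. For $P=\Delta_g+h$, it equals $h-\frac{n-2}{4(n-1)}\hbox{Scal}_g$.

\begin{theorem}\label{th:main}
Let $n\geq 2k+3$ and let $P$ be as in \eqref{def:P}, with $\ker P=\{0\}$. Assume that
\begin{equation}\label{hyp}
\max_Ma_P>0\quad\hbox{and}\quad \nabla a_P(x)\neq0\hbox{ whenever }a_P(x)=0 .
\end{equation}
Then \eqref{eq:main} has a sequence of solutions $(u_\alpha)_\alpha$ such that $\Vert u_\alpha\Vert_{\crit}\to+\infty$.

More precisely, there exist integers $N_\alpha\to+\infty$, points $x_{\alpha,i}\in M$ and scales $\mu_{\alpha,i}>0$, $1\leq i\leq N_\alpha$, such that $m_\alpha:=\sum_i\mu_{\alpha,i}^2\to0$ and, uniformly on $M$,
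$$|u_\alpha-B_\alpha|=o\big(B_\alpha+\sqrt{m_\alpha}\big),\quad\hbox{where } B_\alpha:=a_{n,k}\sum_{i=1}^{N_\alpha}\Big(\frac{\mu_{\alpha,i}}{\mu_{\alpha,i}^2+d_g(\cdot,x_{\alpha,i})^2}\Big)^{\frac{n-2k}{2}}.$$
Moreover $\int_M|u_\alpha|^{\crit}dv_g=N_\alpha\int_{\rn}U^{\crit}dz+o(1)$, and the measures $m_\alpha^{-1}\sum_i\mu_{\alpha,i}^2\delta_{x_{\alpha,i}}$ converge to a probability measure without atoms. If the Green's function of $P$ is positive, then $u_\alpha>0$.
\end{theorem}
In particular, the $u_\alpha$'s blow up on an uncountable set. The assumptions are open, and by Sard's theorem they are dense among the operators with $\max a_P>0$. Coercivity is not required. For instance, if $k\geq2$ and $\hbox{Scal}_g<0$, the theorem applies to every invertible operator $\Delta_g^k+h$. Combined with minimization, it yields the following.

\begin{theorem}\label{th:exist}
Let $n\geq2k+3$ and let $P$ as in \eqref{def:P} be coercive. If $\min_Ma_P\neq0$, then \eqref{eq:main} has a nontrivial solution. In particular, for any coercive $P$, there is at most one $\lambda\geq0$ for which the equation for $P+\lambda\Delta_g^{k-1}$ has only the zero solution.
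\end{theorem}

\noindent For $k=1$, Bahri--Brezis \cite{BB} showed that coercivity gives a positive solution when $n\leq5$, and conjectured the same in all dimensions. For smooth potentials, this conjecture was recently settled by Chen--Ma \cite{CM}. These proofs follow the approach of Bahri--Coron \cite{BC}. They work in the cone of positive functions, where compactness is lost only by integer multiples of the energy of $U$.

\smallskip\noindent For $k\geq2$ the gradient flow does not preserve this cone in general. The sign-changing bubbles, whose energies are unknown, then come into play. The existence results that we know on manifolds without symmetry avoid them in one of two ways. Either they stay at low energy, as in Mazumdar \cite{M}, or they rely on positivity, as in Mazumdar--V\'etois \cite{MV} and Mazumdar--Ndiaye \cite{MN} for the GJMS operator. Theorem \ref{th:exist} has neither restriction.

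\smallskip\noindent Solutions of unbounded energy for a fixed equation have been constructed by means of symmetries: see \cite{BSW}, Wei--Yan \cite{WY}, Chen--Wei--Yan \cite{CWY} and V\'etois--Wang \cite{VW}. Robert--V\'etois \cite{RV} gave examples for perturbations of the Yamabe equation. To our knowledge, on a general manifold the existence of solutions of unbounded energy in Theorem \ref{th:main} is not in the literature even for $k=1$. It shows that the energy bound cannot be dropped from \cite{R2}, nor from the compactness theorem of Druet \cite{D}, on any manifold of dimension $n\geq 2k+3$. We refer to Carletti--Premoselli \cite{CP} and Robert \cite{R1} for high order compactness results under such a bound.

\smallskip\noindent Our results leave three cases open: the dimensions $2k+1$ and $2k+2$, existence when $\min a_P=0$ (this includes the GJMS operator itself), and multiplicity when \eqref{hyp} fails.

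\smallskip\noindent The general idea is to run a minimax argument among sums of $N$ weakly interacting positive peaks, with $N\to+\infty$, and to show that it cannot leave this set. Sign-changing bubbles are then never met. The topological input is the Borsuk--Ulam theorem behind Gromov's waist inequality \cite{G,Me}. For $k=1$, configurations in a common fibre of a map $M\to\rr^{n-1}$ were used by Chen--Ma \cite{CM}. A related minimax with $2^\ell$ peaks gives infinitely many positive solutions of the critical Neumann problem in \cite{Neu}. The use of weighted $L^\infty$ norms follows \cite{WY}, and that of weighted sums of balance equations goes back to Bahri \cite{B}.

\smallskip\noindent Two new ingredients replace the maximum principle. The first is a reduction with pointwise estimates that is uniform in the number of peaks and allows towers and clusters of any shape (Theorem \ref{th:red}). It rests on the potential inequality of Lemma \ref{lem:key}. The second is a lower bound for the critical values of the reduced energy, obtained with logarithmic weights (Proposition \ref{prop:gap}). This bound confines the minimax.

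\section{Preliminary material and notations}
From now on $s:=n-2k\geq3$, $p:=\crit-1$, $f(t):=|t|^{p-1}t$, $d:=d_g$, and $\ker P=\{0\}$. Integrals are over $M$ unless otherwise stated. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $(M,g)$, on $P$, and on a test function or vector field when there is one. They never depend on the number of peaks. We set
$$J(u):=\frac12\int uPu-\frac1{\crit}\int|u|^{\crit},\quad S:=\frac kn\int_{\rn}U^{\crit},\quad \G F(x):=\int\frac{F(y)}{d(x,y)^{s}}\,dv_g(y).$$
Since $P^{-1}$ is a pseudodifferential operator of order $-2k$, we have that $|P^{-1}F|\lesssim\G|F|$.

\smallskip\noindent We fix a symmetric function $\rho\in C^\infty(M\times M)$, equal to $d^2$ near the diagonal and positive off the diagonal. For $x\in M$ and $0<\mu\leq1$, we define
$$U_{x,\mu}:=a_{n,k}\Big(\frac{\mu}{\mu^2+\rho(x,\cdot)}\Big)^{\frac s2},\quad R_{x,\mu}:=PU_{x,\mu}-U_{x,\mu}^p,\quad r_{x,\mu}:=\frac{\mu^{s/2}}{(\mu+d(x,\cdot))^{n-2}}.$$
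The usual convolution estimates give, for $L\geq1$ and $0<t\leq1$,
\begin{gather}
\G(U_{x,\mu}^p)\asymp U_{x,\mu},\qquad \G\big(U_{x,\mu}^p\one_{M-B_{L\mu}(x)}\big)\lesssim L^{-2k}U_{x,\mu},\label{conv:U}\\
\G r_{x,\mu}\lesssim\mu^{\frac s2}(\mu+d(x,\cdot))^{2-s}\lesssim t^2U_{x,\mu}+t^{2-s}\mu^{\frac s2}.\label{conv:r}
\end{gather}
We apply \eqref{conv:U} outside $B_{L\mu}(x)$ and H\"older's inequality inside. This gives a function $\omega$, independent of $(x,\mu)$, with $\omega(t)\to0$ as $t\to0$, such that for any measurable $A\subset M$,
\begin{equation}\label{small:set}
\int_AU_{x,\mu}^{\crit}\leq t\quad\Rightarrow\quad\G(U_{x,\mu}^p\one_A)\leq\omega(t)U_{x,\mu}.
\end{equation}
By the symmetry of $\G$, for all $F\geq0$,
\begin{equation}\label{dual}
\int U_{x,\mu}F\asymp\int U_{x,\mu}^p\,\G F\qquad\hbox{and}\qquad\int F\asymp\int\G F.
\end{equation}
For a smooth vector field $X$, we let $\mathcal X:=X(x)\cdot\nabla_x+X(y)\cdot\nabla_y$. It moves the center $x$ and the variable $y$ together.

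\begin{lemma}\label{lem:one}
Let $\partial$ be a product of at most two of the operators $\mu\partial_\mu$, $\mu\nabla_x$ and $\mathcal X$. Then $|\partial U_{x,\mu}|\lesssim U_{x,\mu}$ and $|\partial R_{x,\mu}|\lesssim r_{x,\mu}$. Moreover, uniformly in $x$ as $\mu\to0$,
\begin{equation}\label{self}
J(U_{x,\mu})=S+\fa(x)\mu^2+o(\mu^2),\quad\hbox{where }\fa:=\frac{a_P}{2}\int_{\rn}|\nabla^{k-1}U|^2.
\end{equation}
This expansion may be differentiated once by $\nabla_x$ or by $\mu\partial_\mu$.
\end{lemma}
\begin{proof}
Away from the diagonal, all the derivatives in question are $O(\mu^{s/2})$. Near the diagonal, we use normal coordinates $z$ at $x$. Then $U_{x,\mu}=\mu^{-s/2}U(z/\mu)$ and
$$P=\Delta^k+\sum_{|\beta|\leq2k}b_\beta(x,z)\partial_z^\beta,$$
where $b_\beta$ is smooth and is $O(|z|^{|\beta|-2k+2})$ for $|\beta|\geq2k-2$. Since $\mathcal X$ is tangent to the diagonal, it reads $X(x)\cdot\partial_x+O(|z|)\partial_z$. The pointwise bounds follow.

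We write $J(U_{x,\mu})=\frac12\int U_{x,\mu}R_{x,\mu}+\frac kn\int U_{x,\mu}^{\crit}$ and set $z=\mu\zeta$. Up to $O(\mu^s)$, the first integral is $\mu^2$ times the integral of
$$\sum_\beta\mu^{2k-2-|\beta|}b_\beta(x,\mu\zeta)\,U\partial^\beta U\sqrt{\det g(\mu\zeta)}.$$
This function and its derivatives by $\nabla_x$ and $\mu\partial_\mu$ are $O((1+|\zeta|)^{2-n-s})$, which is integrable since $s>2$. The second integral is treated in the same way, using $\det g=1+O(|z|^2)$. Dominated convergence gives a differentiable expansion of the form \eqref{self}.

It remains to identify the coefficient. By Plancherel's theorem, the tensors $A^{(l)}$ contribute $\frac12\int_{\rn}|\nabla^{k-1}U|^2$ times the average in the definition of $a_P$. The rest is an $O(n)$-invariant linear function of the curvature tensor, hence a universal multiple of $\hbox{Scal}_g(x)$. We determine it on the unit sphere, with the conformal operator $P=\prod_{j=1}^k\big(\Delta_g+\frac{(n+2j-2)(n-2j)}4\big)$, for which $a_P=0$. There,
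$$a_{n,k}\,\mu^{\frac s2}\Big(\mu^2\cos^2\frac {d(x,\cdot)}2+4\sin^2\frac {d(x,\cdot)}2\Big)^{-\frac s2}$$
is a critical point of $J$ at level $S$. Its squared distance to $U_{x,\mu}$ in the Sobolev space $H_k^2(M)$ is $O\big(\mu^s\int(\mu+d)^{4-n-s}\big)=o(\mu^2)$. So the coefficient vanishes in this case, and \eqref{self} follows.
\end{proof}

\noindent A \emph{configuration} is an element $\xi=(x_i,\mu_i)_{i\leq N}$ of $(M\times(0,1))^N$, $N\geq0$. We write $U_i$, $R_i$, $r_i$ for the corresponding functions, and $\fa_i:=\fa(x_i)$. With $c_0:=a_{n,k}\int_{\rn}U^p$, we set
$$D_{ij}:=\mu_i^2+\mu_j^2+\rho(x_i,x_j),\quad\eps_{ij}:=c_0\Big(\frac{\mu_i\mu_j}{D_{ij}}\Big)^{\frac s2},\quad m:=\sum_i\mu_i^2,\quad I:=\sum_{i<j}\eps_{ij}.$$
We let $\partial_i:=\mu_i\partial_{\mu_i}$ and $\partial_X:=\sum_iX(x_i)\cdot\nabla_{x_i}$. For a function $F$ on $M$ that depends on $\xi$, we have that
\begin{equation}\label{transport}
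\partial_X\int F=\int(\partial_X+X\cdot\nabla+\hbox{div}X)F.
\end{equation}

\begin{lemma}\label{lem:two}
For $i\neq j$, we have that $\int U_i^pU_j\asymp\eps_{ij}$. As $\mu_i,\mu_j,\eps_{ij}\to0$,
$$\int U_i^pU_j=\eps_{ij}+o(\eps_{ij})+O(r_{ij}),\quad\hbox{where }r_{ij}:=\int(r_iU_j+r_jU_i).$$
This expansion may be differentiated once by $\partial_i$, $\partial_j$ or $\partial_X$, with the same errors.
\end{lemma}
\begin{proof}
We have $\int U_i^pU_j\asymp\int U_j^pU_i$ by \eqref{dual}, and $\int(U_i^pU_j-U_j^pU_i)=\int(R_jU_i-R_iU_j)$. With Lemma \ref{lem:one} and \eqref{transport}, we may thus assume that $\mu_i\leq\mu_j$. Integrating over $B_{\mu_i}(x_i)$ gives the lower bound. The upper bound follows from \eqref{conv:U} and $U_j\lesssim\min\{\mu_j^{-s/2},\mu_j^{s/2}d(x_j,\cdot)^{-s}\}$.

If $\eps_{ij}\to0$, then $\mu_i^2=o(D_{ij})$. So on $B_{L\mu_i}(x_i)$, for fixed $L$, the functions $U_j$, $\partial_jU_j$ and $\mathcal XU_j$ differ from their values at $x_i$ by $o(U_j(x_i))$. By \eqref{conv:U} and \eqref{dual}, the complement of this ball contributes $O(L^{-2k}\eps_{ij})$ to the integral and to its derivatives. Up to $o(\eps_{ij})$, and with one derivative, we may therefore replace $\int U_i^pU_j$ by $U_j(x_i)\int U_i^p$, and then by $\eps_{ij}$.
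\end{proof}

\begin{defi}\label{def:adm}
Let $\gamma:=\frac{s-2}{s+1}$ and $K:=4+2\Vert\fa\Vert_\infty$. For $\eta>0$, a configuration is \emph{$\eta$-admissible} if $N\leq\eta^{-\gamma}$ and $m+I\leq K\eta$. We then set
\begin{gather*}
b:=\sqrt\eta,\quad W:=\sum_iU_i,\quad V:=W+b,\quad W_i:=W-U_i,\quad V_i:=V-U_i,\\
\tau_i:=\mu_i^2+\sum_{j\neq i}\eps_{ij}+b\mu_i^{s/2}.
\end{gather*}
\end{defi}
\noindent In the sequel $\eta$ is small, and $o(\cdot)$ refers to $\eta\to0$, uniformly with respect to $\eta$-admissible configurations, indices and points of $M$. H\"older's inequality yields
\begin{equation}\label{charge}
\sum_i\mu_i^{s/2}\leq N^{1/4}m^{3/4}=o(b),\quad\hbox{so that}\quad\sum_i\tau_i\lesssim\eta\ \hbox{ and }\int V\lesssim b.
\end{equation}
We use \eqref{conv:r} with $t\to0$ slowly, together with \eqref{dual}, \eqref{charge} and Lemma \ref{lem:two}. We get that
\begin{equation}\label{est:r}
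\G\Big(\sum_jr_j\Big)=o(V),\qquad\sum_{j\neq i}r_{ij}=o(\tau_i),\qquad\int r_iV+\int U_i^pV_i\lesssim\tau_i.
\end{equation}
Finally, we define the $\rr^{n+1}$-valued functions $Y_i:=(\partial_iU_i,\mu_i\nabla_{x_i}U_i)$ and $Z_i:=U_i^{p-1}Y_i$, by means of a local orthonormal frame.

\section{Balance of the concentration points}
The following theorem is proved in Sections \ref{sec:red} to \ref{sec:key}.

\begin{theorem}\label{th:red}
There exists $\delta_0>0$ with the following property. For $\eta$ small and any $\eta$-admissible $\xi$, there is a unique pair $(\varphi,(c_i)_i)$ with $|\varphi|\leq\delta_0V$ and $c_i\in\rr^{n+1}$ such that $u_\xi:=W+\varphi$ satisfies
\begin{equation}\label{eq:proj}
Pu_\xi=f(u_\xi)+\sum_jc_j\cdot Z_j,\qquad\int\varphi Z_i=0\hbox{ for all }i.
\end{equation}
The function $\Phi(\xi):=J(u_\xi)-NS$ is $C^1$ and invariant under permutations. If $d\Phi(\xi)=0$, then $u_\xi$ solves \eqref{eq:main}. Moreover, for all $i$ and any smooth vector field $X$,
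\begin{gather}
|\varphi|=o(V),\qquad|c_i|+\int U_i^p|\varphi|\lesssim\tau_i,\label{est:phi}\\
\Phi=\sum_i\fa_i\mu_i^2-I+o(\eta),\label{exp:0}\\
\partial_i\Phi=2\fa_i\mu_i^2-\partial_iI+o(\tau_i),\label{exp:mu}\\
\partial_X\Phi=\sum_i(X\cdot\nabla\fa)(x_i)\mu_i^2-\partial_XI+o(\eta).\label{exp:X}
\end{gather}
\end{theorem}
\noindent By uniqueness, $u_\xi$ does not depend on $\eta$. Applying \eqref{exp:0} with $(m+I)/K$ in place of $\eta$, we get that
\begin{equation}\label{interior}
\Phi(\xi)>0\quad\Rightarrow\quad m+I\leq\tfrac K2m,\hbox{ and $\xi$ is $m(\xi)$-admissible.}
\end{equation}
If $\partial$ is $\partial_i$ or a component of $\mu_i\nabla_{x_i}$, differentiating the constraints in \eqref{eq:proj} gives
\begin{equation}\label{dPhi}
\partial\Phi=\sum_jc_j\cdot\int Z_j\,\partial U_i-c_i\cdot\int\varphi\,\partial Z_i.
\end{equation}
We will sum \eqref{exp:mu} against weights $\beta_i\geq0$. With $\sigma_{ij}:=\mu_i^2/D_{ij}$, this reads
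\begin{gather}
\sum_{i<j}\kappa_{ij}\eps_{ij}=\sum_i\beta_i\big(2\fa_i\mu_i^2-\partial_i\Phi\big)+o\Big(\sum_i\beta_i\tau_i\Big),\label{balance}\\
\hbox{where }\kappa_{ij}:=\frac s2\big(\beta_i(1-2\sigma_{ij})+\beta_j(1-2\sigma_{ji})\big).\nonumber
\end{gather}
Since $\eps_{ij}\lesssim\eta$, we have that
\begin{equation}\label{sigma}
\sigma_{ji}\leq\sigma_{ij}\frac{\mu_j}{\mu_i}\lesssim\eta^{2/s}\quad\hbox{whenever }\mu_j\leq\mu_i.
\end{equation}
In particular, $\sigma_{ij}\geq\frac14$ forces $\mu_j\leq\mu_i/3$.

\begin{lemma}\label{lem:weights}
Let $\xi$ be $\eta$-admissible, with $\partial_i\Phi(\xi)\geq-\epsilon$ for all $i$ and some $\epsilon\geq0$. Assume that $\beta_j\geq3\beta_i$ whenever $\sigma_{ij}\geq\frac14$. Then
$$\sum_i\beta_i\tau_i\lesssim\sum_i\beta_i\big(\mu_i^2+b\mu_i^{s/2}+\epsilon\big).$$
\end{lemma}
\begin{proof}
Let $\mu_j\leq\mu_i$, so that $\sigma_{ji}=o(1)$. Both when $\sigma_{ij}<\frac14$ and when $\sigma_{ij}\geq\frac14$, we get that $\kappa_{ij}\gtrsim\beta_i+\beta_j$. The error in \eqref{balance} can then be absorbed.
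\end{proof}

\begin{proposition}\label{prop:gap}
Assume \eqref{hyp}. There exists $c_1>0$ such that the following holds for $\eta$ small. If $\xi$ is $\eta$-admissible, $m(\xi)=\eta$, and $d\Phi(\xi)=\lambda\,dm(\xi)$ for some $\lambda\geq0$, then $\Phi(\xi)\geq c_1\eta$.
\end{proposition}
\begin{proof}
We have $\partial_i\Phi\geq0$ and $\partial_X\Phi=0$. We set $E_\pm:=\sum_i\fa_i^\pm\mu_i^2$, where $\fa^\pm:=\max\{\pm\fa,0\}$.

\smallskip\noindent{\bf Step 1:} we claim that $E_-=o(\eta)$. We take $\beta_i:=\fa_i^-$. Let $\mu_j\leq\mu_i$. If $\sigma_{ij}\leq\frac12$, then $\kappa_{ij}\geq0$. Otherwise $d(x_i,x_j)\lesssim\mu_i$, so that $\beta_j=\beta_i+o(1)$ and $\kappa_{ij}\geq-o(1)$. Then \eqref{balance} gives $\sum_i(\fa_i^-)^2\mu_i^2=o(\eta)$. The claim follows from the Cauchy--Schwarz inequality.

\smallskip\noindent{\bf Step 2:} we claim that $I\leq\theta E_++o(\eta)$ for some $\theta=\theta(s)<1$. Lemma \ref{lem:weights} with $\beta_i:=1/\mu_i$ gives $\sum_i\tau_i/\mu_i\lesssim N\leq\eta^{-1}$. Hence the pairs with $\min\{\mu_i,\mu_j\}<\eta^3$ contribute $O(\eta^2)$ to $I$. We now take
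$$\beta_i:=\min\Big\{\frac{\ln\mu_i}{\ln\eta},3\Big\}-\frac12+\frac1s.$$
Since $\mu_i^2\leq\eta$, we have $\frac1s\leq\beta_i\leq3$. Let $\eta^3\leq\mu_j\leq\mu_i$. If $\sigma_{ij}\leq|\ln\eta|^{-1}$, then
$$\kappa_{ij}\geq\tfrac s2(\beta_i+\beta_j)-o(1)\geq1-o(1).$$
Otherwise \eqref{sigma} gives $\mu_j/\mu_i\lesssim\eta^{2/s}|\ln\eta|$, and then
$$\kappa_{ij}\geq\tfrac s2(\beta_j-\beta_i)-o(1)\geq1-o(1).$$
Therefore \eqref{balance} yields $I\leq\sum_i2\beta_i\fa_i^+\mu_i^2+o(\eta)$. We fix $\gamma'$ with $\gamma<\gamma'<1-\frac2s$. The indices with $\mu_i^2<\eta^{1+\gamma'}$ contribute $O(N\eta^{1+\gamma'})=o(\eta)$ to the last sum. For the others, $2\beta_i\leq\theta:=\gamma'+\frac2s<1$. This proves the claim.

\smallskip\noindent{\bf Step 3: conclusion.} Since $|\mathcal X\rho|\lesssim\rho$, we have $|\partial_XI|\lesssim I$. So \eqref{exp:X} with $X=\nabla\fa$ gives $\sum_i|\nabla\fa(x_i)|^2\mu_i^2\lesssim I+o(\eta)$. By \eqref{hyp}, the function $|\fa|+|\nabla\fa|^2$ has a positive minimum. With Steps 1 and 2, we get that $\eta=m\lesssim E_++o(\eta)$. Finally, \eqref{exp:0} gives $\Phi\geq(1-\theta)E_+-o(\eta)\gtrsim\eta$.
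\end{proof}

\noindent The next result says that peaks may vanish along a Palais--Smale sequence, but that they do not change the value of $\Phi$. We measure covectors with the metric $\sum_i\mu_i^{-2}(|dx_i|_g^2+d\mu_i^2)$.

\begin{proposition}\label{prop:PS}
Fix $\eta$ small and $N$. Let $(\xi^l)_l$ be $\eta$-admissible configurations of $N$ peaks. Assume that $\Phi(\xi^l)\to c>0$ and $|d\Phi-\lambda_l\,dm|(\xi^l)\to0$, where $0\leq\lambda_l\to\lambda<+\infty$. Then, up to extraction, there is an $\eta$-admissible configuration $\xi'$ of $N'$ peaks, $1\leq N'\leq N$, such that
$$\Phi(\xi')=c,\qquad m(\xi')=\lim_lm(\xi^l),\qquad d\Phi(\xi')=\lambda\,dm(\xi').$$
\end{proposition}
\begin{proof}
We may assume that the $x_i^l$, $\mu_i^l$ and $c_i^l$ converge, and that $\mu_1^l\geq\dots\geq\mu_N^l$. Let $N'$ be such that $\mu_i^l\to0$ exactly when $i>N'$. Let $\xi'$ be the limit of the first $N'$ peaks. We apply Lemma \ref{lem:weights} with $\beta_i:=0$ for $i\leq N'$ and $\beta_i:=3^i$ for $i>N'$. With \eqref{est:phi}, we get that
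\begin{equation}\label{vanish}
\tau_i^l\to0,\qquad c_i^l\to0,\qquad\int(U_i^l)^p|\varphi^l|\to0\qquad\hbox{for }i>N'.
\end{equation}
The sequence $(P\varphi^l)_l$ is bounded in $L^1$. So, up to extraction, $\varphi^l\to\varphi$ in $L^1$ and almost everywhere. Moreover
$$|\varphi^l|^{\crit}\leq|\varphi^l|(V^l)^p\leq C|\varphi^l|+C\sum_{i>N'}(U_i^l)^p|\varphi^l|$$
with $C$ independent of $l$. Hence $\varphi^l\to\varphi$ in $L^{\crit}$. We pass to the limit in \eqref{eq:proj}. By uniqueness, $(\varphi,(\lim_l c_i^l)_{i\leq N'})$ is the pair attached to $\xi'$. Then \eqref{dPhi} gives $d\Phi(\xi')=\lambda\,dm(\xi')$.

Next, $u_{\xi^l}-u_{\xi'}-\sum_{i>N'}U_i^l\to0$ in $L^{\crit}$, and the interactions of the vanishing peaks tend to $0$ by \eqref{vanish}. Since
$$J(u_\xi)=\frac kn\int|u_\xi|^{\crit}+\frac12\sum_jc_j\cdot\int Z_ju_\xi,$$
we get that $J(u_{\xi^l})\to J(u_{\xi'})+(N-N')S$, that is $\Phi(\xi')=c$. For the empty configuration, $u_\xi=0$ and $\Phi=0$. So $N'\geq1$.
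\end{proof}

\section{The minimax scheme: proof of Theorems \ref{th:main} and \ref{th:exist}}

\subsection{A Borsuk--Ulam lemma}
Let $N=2^\ell$. We consider the rooted binary tree whose vertices are the words of length at most $\ell$ in the letters $\pm1$, and we label the peaks by its $N$ leaves. Its automorphism group $\Sigma$ has order $2^{N-1}$. We let $T:=(\mathbb{S}^{n-1})^{N-1}$ be the set of families $e=(e_v)$ of unit vectors, indexed by the words $v$ of length less than $\ell$. An element $\sigma\in\Sigma$ acts on $T$ by $(\sigma e)_{\sigma v}=\pm e_v$. The sign is $+$ if $\sigma$ sends the child $(v,1)$ to $(\sigma v,1)$, and $-$ otherwise. For a leaf $i=(i_1,\dots,i_\ell)$, we define
$$y_i(e):=\sum_{q=0}^{\ell-1}4^{-q}\,i_{q+1}\,e_{(i_1,\dots,i_q)}\in\rn.$$
These $N$ points are distinct, and $y_{\sigma i}(\sigma e)=y_i(e)$. So $\Sigma$ acts freely on $T$. We let $H:=\{w\in\rr^N:\sum_iw_i=0\}$, with the action by permutations, and we let $\Pi:\rr^N\to H$ be the orthogonal projection. The following is a variant of Gromov's theorem \cite{G,Me}.

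\begin{lemma}\label{lem:BU}
Let $F:T\times H\to(\rr^{n-1})^N$ and $F':T\times H\to\rr^N$ be continuous and $\Sigma$-equivariant. Assume that $\Pi F'(e,w)-w$ is bounded. Then there is a point at which $F_1=\dots=F_N$ and $F'_1=\dots=F'_N$.
\end{lemma}
\begin{proof}
Equivariant maps $T\times H\to H^{n-1}\times H$ are sections of a vector bundle of rank $n(N-1)$ over the manifold $(T\times H)/\Sigma$, which has dimension $n(N-1)$. Let $\bar y_i\in\rr^{n-1}$ consist of the first $n-1$ coordinates of $y_i$, and consider the section $((\bar y_i(e))_i,w)$. The linear map $(z_v)\mapsto(\sum_q4^{-q}i_{q+1}z_{(i_1,\dots,i_q)})_i$ is an isomorphism from $\rr^{N-1}$ onto $H$. So the section vanishes exactly when $w=0$ and each $e_v$ is $\pm(0,\dots,0,1)$, and these zeros are nondegenerate. They are $2^{N-1}$ points, hence one orbit. Along the linear homotopy from this section to $(\Pi F,\Pi F')$, the zeros stay in a compact set. By the invariance of the intersection number modulo $2$, the section $(\Pi F,\Pi F')$ has a zero.
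\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We take $N=2^\ell$ large and $\eta:=N^{-1/\gamma}$. We let $\C$ be the set of $\eta$-admissible configurations of $N$ peaks with $m\leq\eta$ and $\Phi>0$. By \eqref{interior}, it lies in the interior of the admissible set. We let $\mathcal H$ be the set of continuous $\Sigma$-equivariant maps $h=(x_i,\mu_i)_i:T\times H\to\C$ such that $\Pi(\ln\mu_i(e,w))_i-w$ is bounded. We define
$$c:=\sup_{h\in\mathcal H}\ \inf_{T\times H}\Phi\circ h.$$

\noindent{\bf Step 1:} we claim that $\mathcal H\neq\emptyset$ and $c>0$. We choose a small ball $B_{2r}(x_0)$ on which $\fa\geq\fa_0>0$. For $t>0$, we set
$$x_i(e,w):=\exp_{x_0}(ry_i(e)),\qquad\mu_i(e,w):=\sqrt t\,\exp(w_i)\Big(\sum_j\exp(2w_j)\Big)^{-1/2}.$$
Then $m=t$ and $I\leq C(N)t^{s/2}$. For $t$ small, these configurations are $t$-admissible. Applying \eqref{exp:0} with $t$ in place of $\eta$ gives $\Phi\geq\fa_0t/2$. This proves the claim.

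\smallskip\noindent{\bf Step 2:} we claim that $c=o(\eta)$. We fix a smooth triangulation of $M$, send its vertices to points of $\rr^{n-1}$ in general position, and extend affinely. We get a continuous map $\pi:M\to\rr^{n-1}$, each fibre of which meets each $n$-simplex in at most a segment. So each fibre is covered by $N/2$ balls of radius $O(1/N)$.

Let $h\in\mathcal H$. We apply Lemma \ref{lem:BU} to $F_i:=\pi(x_i)$ and $F_i':=\ln\mu_i$. The image of $h$ then contains a configuration whose centers lie in one fibre and whose scales have a common value $\mu$. At least $N/2$ pairs satisfy $d(x_i,x_j)\lesssim1/N$. Since $\eps_{ij}=o(1)$, we get that $\mu\lesssim1/N$ and $I\gtrsim N(N\mu)^s$. For this configuration, \eqref{exp:0} yields
$$\Phi\leq CN\mu^2-C^{-1}N^{1+s}\mu^s+o(\eta)\leq C'N^{-\frac{s+2}{s-2}}+o(\eta).$$
Since $\eta=N^{-\frac{s+1}{s-2}}$, the claim follows.

\smallskip\noindent{\bf Step 3:} we claim that $\Phi$ has a critical point at level $c$, with at most $N$ peaks and with $m\leq\eta$. Assume not. Then there exists $\epsilon\in(0,c)$ such that on $\C_\epsilon:=\C\cap\{|\Phi-c|\leq\epsilon\}$,
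$$|d\Phi|\geq\epsilon,\qquad\hbox{and}\qquad\inf_{\lambda\geq0}|d\Phi-\lambda\,dm|\geq\epsilon\ \hbox{ where }m=\eta.$$
Indeed, the first bound follows from Proposition \ref{prop:PS} with $\lambda_l=0$. If the second one failed for every $\epsilon$, the multipliers would be bounded, since $d\Phi$ is bounded by \eqref{dPhi}. Propositions \ref{prop:PS} and \ref{prop:gap} would then give $c\geq c_1\eta$, contradicting Step 2.

With a partition of unity and an average over $\Sigma$, we get a smooth equivariant vector field $v$ near $\C_\epsilon$ such that $|v|\leq1$, $d\Phi(v)\geq\epsilon/2$, and $dm(v)<0$ where $m\geq\eta$. We multiply $v$ by a cutoff function of $\Phi$, supported in $(c-\epsilon,c+\epsilon)$ and equal to $1$ on $[c-\frac\epsilon2,c+\frac\epsilon2]$. By \eqref{interior}, the flow $\psi_t$ preserves $\C$ for $t\geq0$. It changes each $\ln\mu_i$ by at most $t$. So it is defined for all $t\geq0$ and preserves $\mathcal H$. If $\inf\Phi\circ h>c-\frac\epsilon2$, then $\inf\Phi\circ\psi_2\circ h\geq c+\frac\epsilon2$. This contradiction proves the claim.

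\smallskip\noindent{\bf Step 4: the limiting measure.} Letting $\ell\to+\infty$, we get critical points $\xi_\alpha$ with $N_\alpha\geq1$ peaks, such that $0<\Phi(\xi_\alpha)\to0$ and $m_\alpha:=m(\xi_\alpha)\to0$. By \eqref{interior}, $\xi_\alpha$ is $m_\alpha$-admissible, and we now apply Theorem \ref{th:red} with $\eta=m_\alpha$. The functions $u_\alpha:=u_{\xi_\alpha}$ solve \eqref{eq:main}. The pointwise estimate of Theorem \ref{th:main} follows from \eqref{est:phi} and \eqref{charge}. The energy identity follows from $\frac kn\int|u_\alpha|^{\crit}=N_\alpha S+\Phi(\xi_\alpha)$.

When $d(x_i,x_j)$ is positive and less than the injectivity radius, we let $e_{ij}$ be the unit vector at $x_i$ that points to $x_j$. Summing over such pairs, and up to extraction,
$$\frac1{m_\alpha}\sum_i\mu_i^2\delta_{x_i}\rightharpoonup\nu\qquad\hbox{and}\qquad\frac s{m_\alpha}\sum_{i<j}\eps_{ij}\frac{\rho(x_i,x_j)}{D_{ij}}\delta_{(x_i,e_{ij})}\rightharpoonup\mathcal V.$$
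Here $\nu$ is a probability measure on $M$ and $\mathcal V$ is a finite measure on the unit tangent bundle. By \eqref{charge}, for any $t>0$, the pairs with $d(x_i,x_j)\geq t$ contribute $o(m_\alpha)$ to $I$. For nearby pairs,
$$\partial_X\rho(x_i,x_j)=2\rho(x_i,x_j)\big(g(\nabla_{e_{ij}}X,e_{ij})+O(d(x_i,x_j))\big).$$
We pass to the limit in \eqref{balance} with $\beta_i=\chi(x_i)$, where $0\leq\chi\in C^\infty(M)$, and in \eqref{exp:X}. This gives
$$\int\chi(x)\,d\mathcal V=2\int\chi\fa\,d\nu,\qquad\int g(\nabla_eX,e)\,d\mathcal V+\int X\cdot\nabla\fa\,d\nu=0.$$

Assume that $\nu(\{x_0\})>0$ for some $x_0\in M$. We take normal coordinates $z$ at $x_0$, and a cutoff function $\chi_r$ supported in $B_r(x_0)$, equal to $1$ near $x_0$, with $|\nabla\chi_r|\lesssim1/r$. Taking $X=\chi_rz$ and letting $r\to0$ gives $\fa(x_0)=0$. We then take $X=\chi_r\nabla\fa$. Since
$$\Big|\int g(\nabla_eX,e)\,d\mathcal V\Big|\lesssim\frac1r\int_{B_r(x_0)}|\fa|\,d\nu\lesssim\nu\big(B_r(x_0)-\{x_0\}\big)\to0,$$
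we get that $\nabla\fa(x_0)=0$, contradicting \eqref{hyp}. So $\nu$ has no atom, and therefore $N_\alpha\to+\infty$.

Finally, \eqref{est:phi} gives $\Vert u_\alpha^-\Vert_\infty\to0$. If the Green's function is positive, then $u_\alpha^-\leq P^{-1}((u_\alpha^-)^p)\lesssim\Vert u_\alpha^-\Vert_\infty^p$. Hence $u_\alpha^-=0$ and $u_\alpha>0$ for $\alpha$ large. This proves Theorem \ref{th:main}.

\subsection{Proof of Theorem \ref{th:exist}}
If $\min a_P>0$, then Theorem \ref{th:main} applies. Assume that $a_P(x)<0$ for some $x\in M$. We set $S_0:=\int_{\rn}U^{\crit}$, so that $S_0^{2k/n}$ is the infimum of the Euclidean Sobolev quotient. By the proof of Lemma \ref{lem:one}, both $\int U_{x,\mu}PU_{x,\mu}$ and $\int U_{x,\mu}^{\crit}$ equal $S_0+O(\mu^2)$. Then \eqref{self} gives
$$\frac{\int U_{x,\mu}PU_{x,\mu}}{\Vert U_{x,\mu}\Vert_{\crit}^2}=S_0^{\frac{2k}n}\Big(1+\frac{2\fa(x)}{S_0}\mu^2+o(\mu^2)\Big)<S_0^{\frac{2k}n}$$
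for $\mu$ small. For a coercive operator, the infimum of this quotient is attained as soon as it is less than $S_0^{2k/n}$ (Mazumdar \cite{M}). A multiple of a minimizer solves \eqref{eq:main}. The last assertion follows from $a_{P+\lambda\Delta_g^{k-1}}=a_P+\lambda$.

\section{Reduction with many peaks: construction and first estimates}\label{sec:red}
The uniformity with respect to $N$ comes from the following lemma, which is proved in Section \ref{sec:key}.

\begin{lemma}\label{lem:key}
For $\eta$-admissible configurations, $\G\big(V^p-\sum_jU_j^p\big)=o(V)$.
\end{lemma}
\noindent We define the disjoint sets $\Omega_i:=\{V_i\leq\eta^{1/2}U_i\}$, and $\Omega_0:=M-\bigcup_i\Omega_i$. By \eqref{est:r}, we have $\int_{M-\Omega_i}U_i^{\crit}\lesssim\eta^{1/2}$. So \eqref{small:set} gives $\G(U_i^p\one_{\Omega_0})=o(U_i)$. We apply Lemma \ref{lem:key} to $\xi$, and to $\xi$ with the $i$-th peak removed. We get that
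\begin{equation}\label{pot}
\G(V^p)\lesssim V,\quad\G(V^p\one_{\Omega_0})=o(V),\quad\G(V_i^p)\lesssim V_i,\quad\G(V_i^p\one_{\Omega_0})=o(V_i).
\end{equation}
With \eqref{dual} and \eqref{est:r}, this yields
\begin{equation}\label{loc}
\int U_i(V^p-U_i^p)\lesssim\int(U_i^pV_i+U_iV_i^p)\lesssim\tau_i,\qquad\int_{\Omega_0}(U_i^pV_i+U_iV_i^p)=o(\tau_i).
\end{equation}
For the first term of the last integral, we have used that $V_i\lesssim\G(b+\sum_{j\neq i}U_j^p)$. We set $L_i:=P-pU_i^{p-1}$. Lemma \ref{lem:one} gives $|L_iY_i|\lesssim r_i$.

\begin{lemma}\label{lem:lin}
Let $\xi$ be $\eta$-admissible with $\eta$ small. For any $F\in L^\infty(M)$, the problem
\begin{equation}\label{eq:lin}
P\varphi-pW^{p-1}\varphi=F+\sum_jc_j\cdot Z_j,\qquad\int\varphi Z_i=0\hbox{ for all }i
\end{equation}
has a unique solution, and $\Vert\varphi/V\Vert_\infty+\max_i|c_i|\lesssim\Vert\G|F|/V\Vert_\infty$. When $N=1$, the same holds with $V$ replaced by $U_1$.
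\end{lemma}
\begin{proof}
By the Fredholm alternative, it is enough to prove the estimate. We test \eqref{eq:lin} against $Y_i$. The matrix $\int Z_i\otimes Y_i$ is uniformly invertible, and $\sum_{j\neq i}\int|Z_j||Y_i|\lesssim\tau_i$. Moreover, \eqref{est:r} and \eqref{loc} give
\begin{equation}\label{lin:err}
\int r_iV+\int U_i(W^{p-1}-U_i^{p-1})V\lesssim\tau_i,
\end{equation}
and \eqref{dual} gives $\int U_i|F|\lesssim\Vert\G|F|/V\Vert_\infty$. Therefore
$$\max_i|c_i|\lesssim\Vert\G|F|/V\Vert_\infty+o(\Vert\varphi/V\Vert_\infty).$$
We now argue by contradiction. Assume that along a sequence with $\eta\to0$ we have $\Vert\varphi/V\Vert_\infty=1$ and $\G|F|=o(V)$. Then $\max_i|c_i|\to0$.

We claim that $\max_i\int U_i^p|\varphi|\to0$. For any sequence of indices $i$, we consider $\hat\varphi(z):=\mu_i^{s/2}\varphi(\exp_{x_i}(\mu_iz))$. We have $|\varphi|\leq U_i+V_i$ and $\int U_i^pV_i\to0$. Also $\int U_i|L_i\varphi|\to0$ by \eqref{lin:err}. By interior elliptic estimates, and up to extraction, $\hat\varphi\to\psi$ in $L^1_{loc}(\rn)$, where
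$$\Delta^k\psi=pU^{p-1}\psi\quad\hbox{and}\quad|\psi|\leq U.$$
In particular $\psi$ is the Riesz potential of $pU^{p-1}\psi$, so that $\nabla^k\psi\in L^2(\rn)$. By Bartsch--Weth--Willem \cite{BWW}, such solutions are linear combinations of $\frac s2U+z\cdot\nabla U$ and of the first derivatives of $U$. The orthogonality conditions pass to the limit, so $\psi=0$. This proves the claim.

On $\Omega_i$ we have $|\varphi|\leq2U_i$, and so, for any $t>0$,
$$W^{p-1}|\varphi|\lesssim tU_i^p+U_i^p\one_{\{|\varphi|>tU_i\}}.$$
The claim, \eqref{small:set} and \eqref{pot} then give $\G(W^{p-1}|\varphi|)=o(V)$. Applying $P^{-1}$ to \eqref{eq:lin}, we get that $|\varphi|=o(V)$, a contradiction. When $N=1$, the same proof works with $b=0$ and $\Omega_1=M$.
\end{proof}

\noindent{\bf Step 1: construction of $\varphi$.} Equation \eqref{eq:proj} is \eqref{eq:lin} with
$$F=W^p-\sum_jU_j^p-\sum_jR_j+Q(\varphi),\qquad Q(\varphi):=f(W+\varphi)-W^p-pW^{p-1}\varphi.$$
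Lemma \ref{lem:key} and \eqref{est:r} give $\G|W^p-\sum_jU_j^p-\sum_jR_j|=o(V)$. For $0\leq w\leq V$ and $|\varphi|\leq\delta V$ with $\delta\leq1$, we have that
\begin{equation}\label{holder}
|f'(w+\varphi)-f'(w)|\lesssim\delta^{\min\{1,p-1\}}V^{p-1}.
\end{equation}
Since $\G(V^p)\lesssim V$, the contraction principle applies on $\{|\varphi|\leq\delta_0V\}$ for $\delta_0$ small. It gives a unique solution, with $|\varphi|=o(V)$ and $\max_i|c_i|=o(1)$. Elliptic regularity gives $\varphi\in C^{2k}(M)$. The implicit function theorem shows that $\xi\mapsto\varphi$ is $C^1$ with values in $C^0(M)\cap H_k^2(M)$. Uniqueness gives the invariance under permutations. If $d\Phi(\xi)=0$, then \eqref{dPhi} gives $\max_i|c_i|=o(\max_i|c_i|)$, so that $u_\xi$ solves \eqref{eq:main}.

\medskip\noindent{\bf Step 2: the equation seen from one peak.} We define
$$e_i(\varphi):=f(W+\varphi)-\sum_jU_j^p-pU_i^{p-1}(W_i+\varphi),$$
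so that \eqref{eq:proj} reads
\begin{equation}\label{eq:i}
\sum_jc_j\cdot Z_j=L_i\varphi+\sum_jR_j-pU_i^{p-1}W_i-e_i(\varphi).
\end{equation}
We claim that for any function $\varphi$ with $|\varphi|=o(V)$,
\begin{equation}\label{est:e}
\int U_i|e_i(\varphi)|=o\Big(\tau_i+\int U_i^p|\varphi|\Big).
\end{equation}
On $\Omega_i$, Taylor's formula gives $|e_i|=o\big(U_i^{p-1}(V_i+|\varphi|)\big)$. On $\Omega_j$ with $j\neq0,i$, we have $|e_i|=o(U_j^p)$. On $\Omega_0$, we insert $f(U_i+\varphi)$ and use \eqref{holder} to get
$$|e_i|\lesssim V^{p-1}V_i+o(V^{p-1}|\varphi|)\lesssim U_i^{p-1}V_i+V_i^p+o(U_i^{p-1}|\varphi|).$$
The claim then follows from Lemma \ref{lem:two} and \eqref{loc}.

\medskip\noindent{\bf Step 3: proof of \eqref{est:phi}.} We write \eqref{eq:i} as $L_i\varphi=c_i\cdot Z_i+F_i$. By \eqref{est:r} and \eqref{est:e},
$$\int U_i|F_i|\lesssim\tau_i+o\Big(\int U_i^p|\varphi|\Big).$$
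Lemma \ref{lem:lin} for the single peak $U_i$ gives $\psi$ and $c'$ such that
$$L_i\psi=U_i^p\,\hbox{sign}(\varphi)+c'\cdot Z_i,\qquad\int\psi Z_i=0,\qquad|\psi|\lesssim U_i.$$
Then $\int U_i^p|\varphi|=\int\varphi L_i\psi=\int\psi F_i$, and so $\int U_i^p|\varphi|\lesssim\tau_i$. Testing against $Y_i$ gives $|c_i|\lesssim\int r_i|\varphi|+\int U_i|F_i|\lesssim\tau_i$. This proves \eqref{est:phi}.

\section{Asymptotics for the reduced energy: end of the proof of Theorem \ref{th:red}}

\noindent{\bf Step 1: proof of \eqref{exp:mu}.} We insert \eqref{eq:i} into \eqref{dPhi}. With \eqref{est:r}, \eqref{est:phi} and \eqref{est:e}, we get that
\begin{align*}
\partial_i\Phi&=\int R_i\,\partial_iU_i-p\int U_i^{p-1}W_i\,\partial_iU_i+o(\tau_i)\\
&=\partial_iJ(U_i)-\sum_{j\neq i}\partial_i\int U_i^pU_j+o(\tau_i).
\end{align*}
Lemmas \ref{lem:one} and \ref{lem:two} and \eqref{est:r} then give \eqref{exp:mu}.

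\medskip\noindent{\bf Step 2: the energy of $W$.} We have that
$$J(W)=\sum_iJ(U_i)-\frac12\sum_{i\neq j}\int U_i^pU_j+\frac12\sum_{i\neq j}\int R_iU_j-\int\mathcal N,$$
where $\mathcal N:=\frac1{\crit}\big(W^{\crit}-\sum_iU_i^{\crit}\big)-\sum_{i\neq j}U_i^pU_j$. As a function of $(U_1,\dots,U_N)$, $\mathcal N$ is homogeneous and $\partial\mathcal N/\partial U_i=e_i(0)$. By Euler's identity and Lemma \ref{lem:one},
$$|\mathcal N|+|(\partial_X+X\cdot\nabla)\mathcal N|\lesssim\sum_iU_i|e_i(0)|.$$
By \eqref{est:e}, the integral of the right-hand side is $o(\eta)$. With \eqref{transport}, \eqref{est:r} and Lemmas \ref{lem:one} and \ref{lem:two}, we get \eqref{exp:0} and \eqref{exp:X} with $\Phi$ replaced by $J(W)-NS$.

\medskip\noindent{\bf Step 3: proof of \eqref{exp:0}.} We define
$$\E:=V^p-\sum_jU_j^p+\sum_jr_j+V^{p-1}|\varphi|+\sum_j|c_j|U_j^p,$$
so that $|PW-W^p|+|P\varphi|\lesssim\E$. It follows from \eqref{est:r}, \eqref{est:phi} and \eqref{loc} that $\int U_i\E\lesssim\tau_i$. Since $\G\E\lesssim V$, we also have $\int\E\lesssim\int V\lesssim b$. Hence $\int V\E\lesssim\eta$, and $\int|\varphi|\E=o(\eta)$. Therefore $J(u_\xi)=J(W)+o(\eta)$, which proves \eqref{exp:0}. By G\r{a}rding's inequality and interpolation, we also get that
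\begin{equation}\label{Hk}
\Vert\varphi\Vert_{H_k^2}^2\lesssim\Big|\int\varphi P\varphi\Big|+\Vert\varphi\Vert_1^2=o(\eta).
\end{equation}

\noindent{\bf Step 4: proof of \eqref{exp:X}.} The function $\partial_XU_i$ is of size $U_i/\mu_i$, which is too large for a direct estimate. So we transport $\varphi$ along with the peaks. We set
$$D:=X\cdot\nabla+\frac1{\crit}\hbox{div}X,\qquad D':=X\cdot\nabla+\frac p{\crit}\hbox{div}X.$$
Then $\int v\,Dw=-\int w\,D'v$ and $\int f(w)Dw=0$. We let $T_i:=(\partial_X+D)U_i$ and $T:=\sum_iT_i$. Lemma \ref{lem:one} gives
$$|T_i|\lesssim U_i,\qquad|(\partial_X+D')R_i|\lesssim r_i,\qquad|(\partial_X+D')Z_i|\lesssim U_i^p.$$
We define $\mathcal A(w):=\int(Pw-f(w))T-\int Pw\,Dw$, so that $\mathcal A(W)=\partial_XJ(W)$. From \eqref{eq:proj} and $\int Z_i\,\partial_X\varphi=-\int\varphi\,\partial_XZ_i$, we get that
$$\partial_X\Phi=\mathcal A(u_\xi)-\sum_ic_i\cdot\int\varphi\,(\partial_X+D')Z_i=\mathcal A(u_\xi)+O\Big(\sum_i\tau_i^2\Big).$$
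Next, we expand:
$$\mathcal A(W+\varphi)-\mathcal A(W)=\int\varphi\big((\partial_X+D')PW-pW^{p-1}T\big)-\int Q(\varphi)T-\int P\varphi\,D\varphi.$$
Since $(\partial_X+D')U_i^p=pU_i^{p-1}T_i$, the factor of $\varphi$ in the first integral is
$$p\sum_i(U_i^{p-1}-W^{p-1})T_i+\sum_i(\partial_X+D')R_i=O(\E).$$
By \eqref{holder}, $|Q(\varphi)T|=o(V\E)$. So the first two integrals are $o(\eta)$. The third one equals $\frac12\int\varphi(PD-D'P)\varphi$. The operator $PD-D'P$ has order at most $2k$, so this is $o(\eta)$ by \eqref{Hk}. Hence $\partial_X\Phi=\partial_XJ(W)+o(\eta)$. With Step 2, this proves \eqref{exp:X} and ends the proof of Theorem \ref{th:red}.

\section{A potential estimate}\label{sec:key}
This section is devoted to the proof of Lemma \ref{lem:key}, which uses only Section 2. We set $h:=V-\max_iU_i$, with $h:=b$ if $N=0$. Then
$$0\leq V^p-\sum_jU_j^p\leq pV^{p-1}h.$$

\noindent{\bf Step 1:} we claim that $\Theta:=\int V^ph=o(1)$. We have $V^ph\lesssim\sum_iU_i^pV_i+h^{\crit}$, and the sum has integral $O(\eta)$ by \eqref{est:r}. Moreover,
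$$(h-b)^2\leq W(h-b)\leq\sum_iU_iW_i=\sum_{i\neq j}U_iU_j.$$
We split $M$ according to which of $\mu_i+d(x_i,\cdot)$ and $\mu_j+d(x_j,\cdot)$ is larger. This gives
$$\int(U_iU_j)^{n/s}\lesssim\eps_{ij}^{n/s}|\ln\eps_{ij}|,\quad\hbox{so that}\quad\Vert U_iU_j\Vert_{n/s}\lesssim\eps_{ij}^{3/4}.$$
Since $N\leq\eta^{-1}$, we get that
$$\Vert h-b\Vert_{\crit}^2\lesssim\sum_{i\neq j}\eps_{ij}^{3/4}\lesssim N^{1/2}I^{3/4}\lesssim\eta^{1/4}.$$
The claim is proved.

\medskip\noindent{\bf Step 2: a weak type bound.} We fix $x\in M$, and we set $\Gamma:=d(x,\cdot)^{-s}$ and $d\mathfrak m:=\Gamma^{\crit}dv_g=d(x,\cdot)^{-2n}dv_g$. This amounts to an inversion at $x$. We claim that
\begin{equation}\label{weak}
\mathfrak m\{V/\Gamma>t\}\lesssim(V(x)/t)^{n/s}\quad\hbox{for all }t>0.
\end{equation}
Since $n/s>1$, the weak Lebesgue space $L^{n/s,\infty}(\mathfrak m)$ has an equivalent norm. So it is enough to prove \eqref{weak} with $V$ replaced by $b$ or by one $U_i$. For $b$, this follows from $\mathfrak m\{d(x,\cdot)>r\}\lesssim r^{-n}$. For $U_i$, we set $\ell_i:=\mu_i+d(x,x_i)$ and write
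$$\frac{U_i(y)}{\Gamma(y)}\lesssim U_i(x)\,\vartheta(y)^s,\quad\hbox{where }\vartheta(y):=\frac{\ell_i\,d(x,y)}{\mu_i+d(y,x_i)}.$$
Let $y$ be such that $\vartheta(y)>r$. If $\mu_i+d(y,x_i)\geq\ell_i/2$, then $d(x,y)>r/2$. Otherwise $d(x,y)\asymp\ell_i$ and $d(y,x_i)\lesssim\ell_i^2/r$. Therefore
$$\mathfrak m\{\vartheta>r\}\lesssim r^{-n}+\ell_i^{-2n}(\ell_i^2/r)^n\lesssim r^{-n}.$$
This proves \eqref{weak}.

\medskip\noindent{\bf Step 3: interpolation.} For $\Lambda>0$, we split $M$ into $\{V>\Lambda\Gamma\}$ and its complement. With \eqref{weak} and $p-\frac ns=\frac{2k}s>0$, we get that
$$\G(V^{p-1}h)(x)\leq\frac\Theta\Lambda+\int_{\{V/\Gamma\leq\Lambda\}}\Big(\frac V\Gamma\Big)^pd\mathfrak m\lesssim\frac\Theta\Lambda+V(x)\big(\Lambda V(x)\big)^{\frac{2k}s}.$$
We take $\Lambda:=\Theta^{1/2}/V(x)$. Then $\G(V^{p-1}h)(x)\lesssim(\Theta^{1/2}+\Theta^{k/s})V(x)$. With Step 1, this proves Lemma \ref{lem:key}.

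\begin{thebibliography}{99}
\bibitem{B} A. Bahri, \emph{Critical points at infinity in some variational problems}, Pitman Research Notes in Mathematics 182, Longman, 1989.
\bibitem{BB} A. Bahri and H. Brezis, \emph{Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent}, Topics in geometry, Birkh\"auser, 1996, 1--100.
\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.
\bibitem{BSW} T. Bartsch, M. Schneider and T. Weth, \emph{Multiple solutions of a critical polyharmonic equation}, J. Reine Angew. Math. 571 (2004), 131--143.
\bibitem{BWW} T. Bartsch, T. Weth and M. Willem, \emph{A Sobolev inequality with remainder term and critical equations on domains with topology for the polyharmonic operator}, Calc. Var. Partial Differential Equations 18 (2003), 253--268.
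\bibitem{CP} L. Carletti and B. Premoselli, \emph{A priori bounds for energy-bounded solutions of critical polyharmonic equations}, arXiv:2605.29690.
\bibitem{CM} H. Chen and L. Ma, \emph{Positive solutions of Yamabe-type equations with general potentials}, arXiv:2610.34417.
\bibitem{CWY} W. Chen, J. Wei and S. Yan, \emph{Infinitely many solutions for the Schr\"odinger equations in $\rr^N$ with critical growth}, J. Differential Equations 252 (2012), 2425--2447.
\bibitem{D} O. Druet, \emph{From one bubble to several bubbles: the low-dimensional case}, J. Differential Geom. 63 (2003), 399--473.
\bibitem{G} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003), 178--215.
\bibitem{M} S. Mazumdar, \emph{GJMS-type operators on a compact Riemannian manifold: best constants and Coron-type solutions}, J. Differential Equations 261 (2016), 4997--5034.
\bibitem{MN} S. Mazumdar and C. B. Ndiaye, \emph{Barycenter technique for the higher order $Q$-curvature equation}, arXiv:2603.06249.
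\bibitem{MV} S. Mazumdar and J. V\'etois, \emph{Existence results for the higher-order $Q$-curvature equation}, arXiv:2007.10180.
\bibitem{Me} Y. Memarian, \emph{On Gromov's waist of the sphere theorem}, arXiv:0911.3972.
\bibitem{R1} F. Robert, \emph{Localization of bubbling for high order nonlinear equations}, arXiv:2501.00531.
\bibitem{R2} F. Robert, \emph{Sharp multiscale control for high order nonlinear equations}, arXiv preprint, September 2025.
\bibitem{RV} F. Robert and J. V\'etois, \emph{Examples of non-isolated blow-up for perturbations of the scalar curvature equation on non-locally conformally flat manifolds}, J. Differential Geom. 98 (2014), 349--356.
\bibitem{VW} J. V\'etois and S. Wang, \emph{Infinitely many solutions for cubic nonlinear Schr\"odinger equations in dimension four}, Adv. Nonlinear Anal. 8 (2019), 715--724.
\bibitem{WY} J. Wei and S. Yan, \emph{Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb{S}^N$}, J. Funct. Anal. 258 (2010), 3048--3081.
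\bibitem{Neu} \emph{Infinitely many positive solutions to the critical Neumann problem by minimax principle}, arXiv:2612.40187.
\end{thebibliography}
\end{document}
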